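\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kr}{\boxtimes}
\newcommand{\dg}{\trianglerighteq}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Complexity of Tensor Catalysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
No algorithm can decide whether one $3$-dimensional tensor can be converted into another if the conversion may act on many copies at once, or may borrow a catalyst. We prove this over every field, for exact conversion (restriction) and for approximate conversion (degeneration), in the latter case already for tensors with three slices. Hence the convertibility criteria asked for by Chen, Chitambar, Duan, Ji and Winter~\cite{CCDJW10} cannot be effective. The proof also yields a universality result for tensors of one fixed format.
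\end{abstract}

\section{Introduction}

A $3$-dimensional tensor over a field $\F$ is a stack $S=(S_1,\dots,S_m)$ of matrices of equal size, called its {\em slices}. We can simplify it by taking linear combinations of rows, of columns, and of slices. If a tensor $T$ arises in this way, that is, if
\[ T_j=\sum_i f_{ji}\,gS_ih \qquad\text{for all } j \]
with matrices $f,g,h$, then $T$ is a {\em restriction} of $S$, and we write $S\geq T$. If $f,g,h$ may have Laurent series in $\eps$ as entries, and the equations need only hold up to $O(\eps)$, then $T$ is a {\em degeneration} of $S$, and we write $S\dg T$. These are the two standard reductions between bilinear problems; for diagonal $S$ they define rank and border rank. Over $\mathbb{C}$, a tensor is also a pure quantum state of three parties. Restriction then is conversion by stochastic local operations and classical communication (SLOCC), and degeneration is SLOCC conversion with arbitrarily small error.

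The complexity of a single restriction is well understood. H{\aa}stad~\cite{H90} proved it NP-hard, and by Schaefer and \v{S}tefankovi\v{c}~\cite{SS18} and Shitov~\cite{Sh16} it is equivalent to the existential theory of $\F$, even for diagonal $S$. In particular, it is decidable over $\mathbb{C}$, $\mathbb{R}$, and finite fields.

In both fast matrix multiplication and entanglement theory, however, tensors are rarely converted one at a time. Let $S\kr T$ be the Kronecker product, whose slices are the matrices $S_i\otimes T_j$, and let $S^n$ be the $n$-th Kronecker power. It can happen that $S\not\geq T$ while $S^n\geq T^n$ for some $n$, or while $S\kr C\geq T\kr C$ for some nonzero tensor $C$, a {\em catalyst}. Catalysis was discovered by Jonathan and Plenio~\cite{JP99} for deterministic conversions between two parties. For SLOCC it takes three parties, since matrix rank is multiplicative. Chen, Chitambar, Duan, Ji and Winter~\cite{CCDJW10} showed that three parties suffice, and asked for necessary and sufficient conditions for many-copy and for catalytic convertibility. Wolf, Cubitt and P\'erez-Garc\'{\i}a~\cite{WCP11} raised the general issue of whether such questions, which quantify over the number of copies or over a dimension, are decidable.

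There are good conditions in each direction. It is necessary that every point of Strassen's asymptotic spectrum~\cite{St88} be at least as large on $S$ as on $T$, and strict inequalities are sufficient for a catalyst; see Fritz~\cite{F23}. We show that no algorithm can close the gap between the two.

\begin{theorem}\label{thm:main}
Let $\F$ be a field. Each of the following questions about $3$-dimensional tensors $S,T$ with integer entries is undecidable over $\F$.
\begin{enumerate}
\item[$(i)$] Is $S^n\geq T^n$ for some $n\geq1$?
\item[$(ii)$] Is $S\kr C\geq T\kr C$ for some $C\neq0$?
\item[$(iii)$] Is $S^n\dg T^n$ for some $n\geq1$?
\item[$(iv)$] Is $S\kr C\dg T\kr C$ for some $C\neq0$?
\end{enumerate}
Questions $(iii)$ and $(iv)$ remain undecidable if $S$ and $T$ have three slices.
\end{theorem}

The number of parties is optimal, and for approximate conversion one party need only hold a qutrit. We know of no published undecidability result for these questions. Over $\mathbb{C}$ each of them is decidable by quantifier elimination once $n$, or the format of $C$, is fixed. So neither the number of copies nor the size of the catalyst has a computable bound.

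In characteristic $0$ the tensors do not even have to grow.

\begin{theorem}\label{thm:univ}
Let $\F$ have characteristic $0$, and let $W\subseteq\mathbb{Z}$ be recursively enumerable. There are integer tensors $S,T',T''$ such that, for $\theta\in\F$ and $T=T'+\theta T''$, each of the questions $(i)$ and $(ii)$ has a positive answer if and only if $\theta\in W$.
\end{theorem}

Thus in some fixed format the convertible pairs form an undecidable set, and over $\mathbb{C}$ that set is not semialgebraic. Figure~\ref{fig:sum} collects the results.

\begin{figure}[htb]
\centering
\begin{tabular}{l|l|l}
 & restriction & degeneration\\\hline
one copy & decidable & decidable\\
many copies & undecidable in a fixed format & undecidable for three slices\\
catalyst & undecidable in a fixed format & undecidable for three slices
\end{tabular}
\caption{Converting $3$-dimensional tensors over $\mathbb{C}$.}\label{fig:sum}
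\end{figure}

From~\cite{SS18} we take the route that leads from polynomial equations, via a quadratic system, to a matrix whose coefficient matrices become slices. Our unknowns are matrices of unspecified size, and the catalyst supplies the size. The main difficulty is that a catalyst is an arbitrary tensor, which a conversion may mix with the input. We construct tensors for which every catalyst can be replaced by an identity matrix. Degenerations need a second idea, since an unsolvable system may have approximate solutions. For them we encode a computation in a rank inequality, in such a way that errors shrink at each step.

\begin{remark}
Two recent preprints~\cite{A26,B26} show that the validity of linear rank inequalities is undecidable. They are the work closest to our Section~\ref{sec:rank}, and the first also applies Shannon-type inequalities along a path. We need valid inequalities to be witnessed by degenerations, so we give a separate construction.
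\end{remark}

\section{Definitions and Tools}

\subsection{Tensors}

We identify a tensor $M=(M_1,\dots,M_m)$ with the {\em pencil} $\sum_i x_iM_i$, a matrix of linear forms. For a tuple $Y$ of matrices of equal size, let $M(Y)=\sum_iM_i\otimes Y_i$. We write $\diag(M,M')$ for the block diagonal sum of pencils in the same variables, and keep $\oplus$ for the direct sum of tensors, in which the variables are disjoint. Let $E_N$ be the tensor with the single slice $I_N$. Then $M^{(N)}:=M\kr E_N$ is, up to permuting rows and columns, the block diagonal sum of $N$ copies of $M$.

A restriction or degeneration is {\em slicewise} if $f$ is the identity; we then write $\geq_s$ or $\dg_s$. All four relations are transitive, survive field extensions, and are unaffected by zero rows and columns. If $M\dg_sM'$, then $\rk M(Y)\geq\rk M'(Y)$ for all $Y$. In a degeneration between tensors of the same format we can make $f,g,h$ invertible, by adding a high power of $\eps$ times the identity. Over an algebraically closed field, a point lies in the Zariski closure of the image of a polynomial map $\phi$ if and only if it equals $\phi(u)+O(\eps)$ for some $u$ with coordinates in $\F((\eps))$. See~\cite[Chapters 15 and 20]{BCS97} for these facts.

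The first part of the next lemma is from~\cite{CCDJW10}, following~\cite{DFLY05}.

\begin{lemma}\label{lem:copies}
The following hold for $\geq$, and likewise for $\dg$.
\begin{enumerate}
\item[$(a)$] If $S^n\geq T^n$, then $S\kr C\geq T\kr C$ for $C=\bigoplus_{k=0}^{n-1}S^k\kr T^{n-1-k}$.
\item[$(b)$] If $S^{(2^n)}\geq T^{(2^n)}$, then $(S\kr E_2)^n\geq(T\kr E_2)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
In $(a)$ the two sides have the same summands except for $S^n$ and $T^n$. In $(b)$ we have $(S\kr E_2)^n=S^n\kr E_{2^n}$, and we convert the $n$ factors one after the other.
\end{proof}

\subsection{Dual Pencils}

For a pencil $X$, let $K(X)$ be the space of tuples $a=(a_1,\dots,a_m)$ with $a_i$ in the column space of $X_i$ and $\sum_ia_i=0$. Define $J(X)$ in the same way using row spaces. On $J(X)\times K(X)$ we have $m$ bilinear forms
\[ \langle\beta,a\rangle_i=\beta_i\xi,\qquad\text{where }X_i\xi=a_i. \]
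The choice of $\xi$ does not matter, since $\beta_i$ vanishes on $\ker X_i$. The matrices of these forms make up the {\em dual pencil} $X^\vee$. For $i\neq k$, let $K_{ik}(X)$ and $J_{ik}(X)$ consist of the tuples supported on $\{i,k\}$. Their dimensions are those of the intersections of the column spaces, and of the row spaces, of $X_i$ and $X_k$.

The {\em limit} of a subspace defined over $\F((\eps))$ is obtained by reducing modulo $\eps$ its vectors with entries in $\F[[\eps]]$. It has the same dimension as the subspace.

\begin{lemma}\label{lem:dual}
Let $X,X'$ be pencils over $\F$ with $\rk X_i=\rk X'_i$ for all $i$. Suppose $t_i\,gX_ih=X'_i+O(\eps)$, with nonzero scalars $t_i$ and matrices $g,h$ over $\F((\eps))$. For subspaces $U\subseteq K(X)$ and $W\subseteq J(X)$, let $U'$ and $W'$ be the limits of the spans of $gU$ and $Wh$.
\begin{enumerate}
\item[$(a)$] We have $U'\subseteq K(X')$, $W'\subseteq J(X')$, $\dim U'=\dim U$, and $\dim W'=\dim W$. In particular, $\dim K_{ik}(X)\leq\dim K_{ik}(X')$, and likewise for $J_{ik}$.
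\item[$(b)$] In suitable bases over $\F((\eps))$, independent of $i$, the matrix of $t_i^{-1}\langle\cdot,\cdot\rangle_i$ on $W\times U$ tends to the matrix of $\langle\cdot,\cdot\rangle_i$ on $W'\times U'$.
\end{enumerate}
If $t_i=1$ and $g,h$ are constant, then $\langle\beta h,ga\rangle_i=\langle\beta,a\rangle_i$.
\end{lemma}
\begin{proof}
The rank of $X''_i=t_igX_ih$ lies between $\rk X'_i$ and $\rk X_i$, so all three ranks agree. Hence $g$ maps the column space of $X_i$ isomorphically onto that of $X''_i$, and $h$ does the same for row spaces. If $X''_i\xi=ga_i$, then $X_i(t_ih\xi)=a_i$. So for $X''$ we have $\langle\beta h,ga\rangle_i=t_i^{-1}\langle\beta,a\rangle_i$.

Since its rank does not drop modulo $\eps$, the matrix $X''_i$ has Smith form $\diag(I,0)$ over $\F[[\eps]]$. An integral vector in its column space therefore has an integral preimage, and the same holds for rows. Choose bases for the integral vectors in the spans of $gU$ and $Wh$, and reduce modulo $\eps$.
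\end{proof}

\subsection{Logic and Computability}

We use two sources of undecidability.

\begin{lemma}[Slobodskoi~\cite{Sl81}; see also~\cite{BW15}]\label{lem:slob}
It is undecidable, given a finite group presentation and a word $w$, whether $w$ has nontrivial image in some finite quotient.
\end{lemma}

A {\em Collatz map} is a map $f$ on the positive integers given by $f(\mu s+i)=a_is+b_i$ for $1\leq i\leq\mu$ and $s\geq0$, where $\mu,a_i,b_i$ are positive integers.

\begin{lemma}[Minsky~\cite{Mi67}, Conway~\cite{C72}]\label{lem:collatz}
Suppose we are given a Collatz map and positive integers $t_0,t_+,t_-$, with the promise that the orbit of $t_0$ is finite and contains exactly one of $t_+,t_-$. No algorithm determines which one.
\end{lemma}
\begin{proof}
Take a two-counter machine that empties its counters before it accepts or rejects. Name its states by primes $p>3$, and encode a configuration as $2^a3^bp$. A step multiplies this number by a rational which depends only on its residue modulo $\mu=6\prod p$. On residue classes with no instruction let $f(t)=t$. Let $t_+,t_-$ be the accepting and the rejecting state. The claim follows since accepting and rejecting computations are recursively inseparable.
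\end{proof}

\section{Undecidability of Catalysis}

We first obtain two undecidable problems about slicewise conversion of multiples, one for restriction and one for degeneration. Section~\ref{sec:cat} turns both into questions about catalysts.

\subsection{A Matrix Equation Problem}

A {\em system} is a finite set of polynomial equations in noncommuting unknowns. A solution of {\em size} $N\geq1$ assigns $N\times N$ matrices to the unknowns.

\begin{lemma}\label{lem:eq}
From a system we can construct a pencil $M$ in $m\geq3$ variables such that, for the $1\times1$ pencil $M'=(x_1)$, the system has a solution of size $N$ if and only if $M^{(N)}\geq_sM'^{(N)}$. This holds over any field containing the coefficients. The entries of the slices of $M$ are integer affine functions of the coefficients.
\end{lemma}
\begin{proof}
Introduce new unknowns for partial products, so that every equation takes the form $\sum_{u,v\geq0}\alpha_{uv}X_uX_v=0$, where $X_0=1$. Consider the bilinear equations
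\[ g_0h_0=1,\qquad g_uh_0-g_0h_u=0,\qquad \sum_{u,v}\alpha_{uv}g_uh_v=0. \]
A solution $X$ gives the solution $g_u=h_u=X_u$. Conversely, given $g$ and $h$, put $X_u=g_uh_0=g_0h_u$. The matrices are square, so $h_0g_0=1$ and $X_uX_v=g_uh_v$.

Let $M_i$ be the coefficient matrix of the left side of the $i$-th bilinear equation, adding equations $0=0$ if necessary. With $g$ the block row of the $g_u$ and $h$ the block column of the $h_u$, the equations say that $gM^{(N)}h=M'^{(N)}$.
\end{proof}

Since $g(M_1\otimes I_N)h=I_N$, in such a restriction $g$ is surjective and $h$ is injective.

\begin{example}\label{ex:even}
The system $X^2=0$, $XY+YX=1$ has a solution of size $2$, given by the two off-diagonal matrix units. It has none of odd size, since the equations force the kernel of $X$ to equal its image.\qed
\end{example}

Passing from finite groups to matrices is a known way of obtaining undecidability, see for instance~\cite{KT18}. We need a version that controls the size of solutions.

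\begin{lemma}\label{lem:group}
From a finite presentation and a word $w$ we can construct a system with integer coefficients with the following properties. If $w$ is nontrivial in some finite quotient, the system has solutions over $\F$ of all large sizes. Otherwise it has no solution over $\Fb$.
\end{lemma}
\begin{proof}
Take unknowns for the generators and their inverses, the equations of the presentation, and the equation $\sum_{s=1}^3A_s(w-1)B_s=1$. A solution yields a finitely generated linear group in which $w\neq1$, and such groups are residually finite by Malcev's theorem~\cite{Ma40}.

Conversely, let $w$ be nontrivial in the finite quotient $G$. In the regular representation $w$ is a permutation with at most $|G|/2$ cycles, so $\rk(w-1)\geq|G|/2$. For $N\geq3|G|$ take $\lfloor N/|G|\rfloor$ regular representations, and fill up with trivial ones. Then $\rk(w-1)\geq N/3$, so suitable $A_s,B_s$ exist.
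\end{proof}

\subsection{A Rank Inequality Problem}\label{sec:rank}

The goal of this section is the following lemma.

\begin{lemma}\label{lem:rank}
From an instance of Lemma~\ref{lem:collatz} we can construct integer pencils $M,M'$ of the same size, in three variables, such that over every field $\F$:
\begin{enumerate}
\item[$(a)$] if the orbit contains $t_+$, then $M^{(N)}\dg_sM'^{(N)}$ for all large $N$;
\item[$(b)$] if the orbit contains $t_-$, then $\rk M(Y)<\rk M'(Y)$ for some $Y$.
\end{enumerate}
\end{lemma}

We produce the degeneration by calculating with formal ranks, in the manner of Malcolmson~\cite{Ma80}. Fix a finite set of variables, and consider rational linear combinations of symbols $[M]$, one for each pencil. Call a combination {\em nonnegative} if some positive integer multiple of it can be written as $\sum_j[A_j]-\sum_j[B_j]$ with
\[ \diag(A_1,A_2,\dots,X)\dg_s\diag(B_1,B_2,\dots,X)\qquad\text{for some pencil }X. \]
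Nonnegative combinations are closed under sums and positive rational multiples. This defines a preorder, and we identify combinations that bound each other. We write $|a|\leq b$ for $-b\leq a\leq b$. Clearly $[M]\geq0$ and $[\diag(M,M')]=[M]+[M']$. {\em Evaluation at $Y$}, the linear map $[M]\mapsto\rk M(Y)$, preserves inequalities.

Let $[P;Q]$ be the symbol of $P$ stacked on $Q$, and let $[Q\mid P]=[P;Q]-[P]\geq0$. Let $\Delta$ be the diagonal matrix of all variables, and let $u=[\Delta]$.

\begin{lemma}\label{lem:calc}
\begin{enumerate}
\item[$(a)$] $[Q\mid P]$ does not increase if rows are added to $P$, or if the same columns are deleted from $P$ and $Q$.
\item[$(b)$] If $[M]-[M']\geq\delta u$ with $\delta>0$, then $\diag(M,\Delta)^{(N)}\dg_s\diag(M',\Delta)^{(N)}$ for all large $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ Row and column operations give
\[
\begin{pmatrix}Q&0\\P&0\\0&B\\0&P\end{pmatrix}\to
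\begin{pmatrix}Q&0\\P&0\\B&B\\0&P\end{pmatrix},\qquad
\begin{pmatrix}P_1&P_2&0\\Q_1&Q_2&0\\0&0&P_1\end{pmatrix}\to
\begin{pmatrix}0&P_2&P_1\\Q_1&Q_2&0\\-P_1&0&P_1\end{pmatrix}.
\]
A block triangular pencil degenerates slicewise to its block diagonal. Hence $[Q;P]+[B;P]\geq[Q;P;B]+[P]$. For $P=(P_1\ P_2)$ and $Q=(Q_1\ Q_2)$ we likewise get $[P;Q]+[P_1]\geq[P]+[P_1;Q_1]$.

$(b)$ Let $A=\diag(M,\Delta)$ and $B=\diag(M',\Delta)$. Splitting slices into matrices of rank one shows that every pencil is a slicewise restriction of some $\Delta^{(j)}$. So $[A]-[B]\geq\delta'[B]$ for some $\delta'>0$, and there are $n$ and $X$ with $\diag(A^{(n)},X)\dg_s\diag(B^{(n+1)},X)$. Choose $j$ with $A^{(j)}\geq_sX$. Applying the degeneration $k$ times gives $A^{(nk+j)}\dg_sB^{(nk+k)}$. Every large $N$ satisfies $nk+j\leq N\leq nk+k$ for some $k$.
\end{proof}

Now let $P=P(z)$ be a polynomial in a new indeterminate $z$, with pencils as coefficients. Inside brackets, we identify a row of polynomials with the row of all their coefficients. A subscript $t$ on a bracket means that only the columns for $z^0,\dots,z^{t-1}$ are kept. Define
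\[ \tau_t(P)=[P;zP;\dots;z^{t-1}P]_t,\qquad \gamma_t=\tau_{t+1}-\tau_t,\qquad \sigma_t=\gamma_t-\gamma_{t-1}, \]
with $\tau_t=0$ for $t\leq0$.

\begin{observation}\label{obs:sigma}
These quantities are additive under $\diag$, and have the following properties.
\begin{enumerate}
\item Evaluated at $Y$, $\sigma_t(P)$ is the number of invariant factors of the polynomial matrix $P(Y)$ that vanish to order exactly $t$ at $z=0$.
\item For $a\geq1$ and $b\geq0$, $\sigma_t(z^bP(z^a))$ equals $\sigma_s(P)$ if $t=as+b$ for an integer $s\geq0$, and is $0$ otherwise.
\item For a variable $v$, $\sigma_0(v)=[v]$, and $\sigma_t(v)=0$ for $t\neq0$.
\item For variables $x,x'$, $|\sigma_t(x+zx')|\leq[x]+[x']$.
\end{enumerate}
\end{observation}

For part 1, an invariant factor of order $s$ contributes $\max(t-s,0)$ to $\tau_t$. For part 2, we have $\tau_t(zP)=\tau_{t-1}(P)$. Also, sorting exponents modulo $a$ gives $\tau_{as+c}(P(z^a))=c\,\tau_{s+1}(P)+(a-c)\,\tau_s(P)$ for $0\leq c\leq a$. Part 3 holds since $\tau_t(v)=t[v]$ for $t\geq0$. Part 4 holds since $\gamma_t(P)=[P\mid zP;\dots;z^tP]_{t+1}$ lies between $0$ and $[P]$.

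The next lemma is a formal analogue of the interlacing of invariant factors~\cite{T79}. What matters is that its bounds do not depend on $t$.

\begin{lemma}\label{lem:inter}
Let $Z$ be obtained from $P$ by appending $q$ zero columns, and then further rows $Q$. Suppose that $q$ of the rows of $Q$ form the matrix $yI_q$ in the new columns, for a variable $y$. Then, for all $t,\ell\geq0$,
\[ q[y]\leq\gamma_t(Z)-\gamma_t(P)\leq[Q\mid P;zZ;\dots;z^\ell Z]. \]
\end{lemma}
\begin{proof}
Let $\phi_t=\tau_t(Z)-\tau_t(P)=[Q;\dots;z^{t-1}Q\mid P;\dots;z^{t-1}P]_t$. We bound $\phi_{t+1}-\phi_t$ using Lemma~\ref{lem:calc}$(a)$. First,
\[ \phi_{t+1}=[z^tQ\mid P;\dots;z^tP]_{t+1}+[Q;\dots;z^{t-1}Q\mid P;\dots;z^tP;z^tQ]_{t+1}. \]
Keeping only the new columns for $z^t$ shows that the first term is at least $q[y]$. Deleting all columns for $z^t$ shows that the second is at least $\phi_t$. Next,
\[ \phi_{t+1}=[zQ;\dots;z^tQ\mid P;\dots;z^tP]_{t+1}+[Q\mid P;zZ;\dots;z^tZ]_{t+1}. \]
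Removing $P$ from the condition shows that the first term is at most $\phi_t$. In the second term the rows $z^jZ$ with $j>t$ are truncated to zero, so they can be added for free. Removing the rows with $j>\ell$ and restoring the deleted columns gives the upper bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Let $t_0,t_1,\dots$ be the orbit. Let $c=\max_i(a_i+b_i)$, so that $f(t)\leq ct$, and let $D=c+t_0+2\mu$. The weights
\[ \omega(t)=\sum_{j:\,t_j=t}D^{-j-1} \]
are rational, since the orbit is eventually periodic, and they are positive exactly on the orbit. They satisfy
\begin{equation}\label{eq:omega}
D\omega(t)-\sum_{f(t')=t}\omega(t')=\delta_{t,t_0},\qquad \sum_tt\,\omega(t)\leq\frac{t_0}{D-c}\leq1.
\end{equation}
We use them only in the analysis.

\medskip\noindent{\bf The construction.}
Take variables $y$ and $x_i,x'_i,v_i$ for $1\leq i\leq\mu$. Put $U_i(z)=x_i+zx'_i$, and define
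\[ n(\mu s+i)=\sigma_s(U_i)-\delta_{s,0}[v_i]. \]
Let $P$ and $P'$ be the diagonal matrices of size $q=\mu D+\mu+1$ with the following entries:
\begin{itemize}
\item $P$ has one entry $0$ and, for each $i$, one entry $z^{b_i}v_i$ and $D$ entries $z^iU_i(z^\mu)$;
\item $P'$ has one entry $z^{t_0}y$ and, for each $i$, one entry $z^{b_i}U_i(z^{a_i})$ and $D$ entries $z^iv_i$.
\end{itemize}
By Observation~\ref{obs:sigma}, for all $t\geq1$,
\begin{equation}\label{eq:rec}
\sigma_t(P)-\sigma_t(P')=Dn(t)-\sum_{f(t')=t}n(t')-\delta_{t,t_0}[y].
\end{equation}
Let $k$ be the largest degree in $P$ and $P'$. Let $A,A'$ be $q\times q$ matrices of polynomials of degree $k$ whose coefficients are distinct new variables, and let
\[ Z=\begin{pmatrix}P&0\\0&P'\\A&yI\\yI&A'\end{pmatrix}. \]
Let $Q$ be $Z$ without its first block row, and $Q'$ be $Z$ without its second. Put
\begin{align*}
e_1&=[Q\mid(P\ 0);zZ;\dots;z^{2k}Z]-q[y],\\
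e_2&=[Q'\mid(0\ P');zZ;\dots;z^{2k}Z]-q[y].
\end{align*}
By Lemma~\ref{lem:inter}, both are nonnegative, and for $t\geq1$ we have $|\sigma_t(Z)-\sigma_t(P)|\leq e_1$ and $|\sigma_t(Z)-\sigma_t(P')|\leq e_2$. Let $e=e_1+e_2+\sum_x[x\mid y]$, where $x$ ranges over all variables, say $\nu$ in number. Then
\begin{equation}\label{eq:err}
|\sigma_t(P)-\sigma_t(P')|\leq e\quad(t\geq1),\qquad u\leq\nu[y]+e.
\end{equation}
The expression $3e+n(t_+)-n(t_-)$ is an explicit integer combination of symbols. Collect its positive and its negative terms to write it as $[M]-[M']$.

\medskip\noindent{\bf The orbit contains $t_+$.}
Let $\eta(t)=n(t)-\omega(t)[y]$. Observation~\ref{obs:sigma} gives $|\eta(t)|\leq u$, and \eqref{eq:omega}--\eqref{eq:err} give
\[ \Bigl|D\eta(t)-\sum_{f(t')=t}\eta(t')\Bigr|\leq e. \]
Each $t$ has at most $\mu\leq D/2$ preimages. So a bound $|\eta(t)|\leq B$ for all $t$ implies $|\eta(t)|\leq(B+e)/2$ for all $t$. By induction, $|\eta(t)|\leq e+2^{-j}u$ for all $j$. Since $\omega(t_-)=0$ and $0<\omega(t_+)\leq1$, we get
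\[ [M]-[M']\geq e+\omega(t_+)[y]-2^{1-j}u\geq\bigl(\omega(t_+)/\nu-2^{1-j}\bigr)u. \]
For large $j$ the coefficient is positive, and Lemma~\ref{lem:calc}$(b)$ applies.

\medskip\noindent{\bf The orbit contains $t_-$.}
Choose $d\geq1$ so that all $d\omega(t)$ are integers. We define a tuple $Y$ of $d\times d$ matrices. Set $y=I_d$. Let $N_s$ be the nilpotent Jordan block of size $s$. Choose $x_i,x'_i$ so that $U_i$ is block diagonal, with $d\omega(\mu s+i)$ blocks $zI_s-N_s$ for each $s\geq1$, an identity block of size $d\omega(i)$, and zeros. These blocks fit by~\eqref{eq:omega}. Let $v_i$ be a diagonal $0/1$ matrix of rank $\sum_{s\geq1}(s-1)d\omega(\mu s+i)$. The invariant factors of $zI_s-N_s$ are $1,\dots,1,z^s$, so $n(t)$ evaluates to $d\omega(t)$ for all $t$. Hence~\eqref{eq:rec} evaluates to $0$.

Both $P(Y)$ and $P'(Y)$ are block diagonal. Each nonzero block is monic of degree at most $k$, is divisible by $z$, and has a power of $z$ as its determinant. By Observation~\ref{obs:sigma} the two matrices therefore have the same invariant factors. So the quotients $H,H'$ of $\F[z]^{qd}$ by their row modules are isomorphic.

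In each quotient, the unit vectors of the zero blocks form a basis of a free summand. The other unit vectors generate the torsion submodule, whose elements are represented by rows of degree less than $k$. Choose an isomorphism $\psi:H'\to H$ that matches the two free bases. Then $\psi$ and $\psi^{-1}$ send unit vectors to classes of rows of degree at most $k$. We can thus choose the values of $A$ and $A'$ so that every row $(p,p')$ of $Z(Y)$ satisfies $p+\psi(p')=0$ in $H$.

For such a row, $(p,p')-p'\cdot(A\ I)=(p-p'A,0)$. Here $p-p'A$ has degree at most $2k$ and vanishes in $H$. As the nonzero blocks are monic, it equals $p''P(Y)$ for some $p''$ of degree at most $2k$. Hence all rows of $Z(Y)$ lie in the $\F$-span of the rows of $z^j(P\ 0)$ and $z^j(A\ I)$ with $0\leq j\leq2k$. Of these, only the $qd$ rows of $(A\ I)$ are missing from the condition in $e_1$. So $e_1$ evaluates to $0$, and by symmetry so does $e_2$. So does each $[x\mid y]$, because $y=I_d$. We conclude that
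\[ \rk M(Y)-\rk M'(Y)=-d\omega(t_-)<0. \]

Append the block $\Delta$ to $M$ and $M'$, and pad them with zeros to a common size. Now $(a)$ and $(b)$ hold, though with $\nu$ variables.

\medskip\noindent{\bf Three variables.}
Replace $M=(M_1,\dots,M_\nu)$, and likewise $M'$, by
\[ \Phi(M)=\begin{pmatrix}w_3M_1&w_3M_2&\cdots&w_3M_\nu\\-w_2I&w_1I&&\\&\ddots&\ddots&\\&&-w_2I&w_1I\end{pmatrix}. \]
The map $\Phi$ is affine, and commutes with taking multiples up to permutations. For invertible $g,h$, the pencil $\Phi(gMh)$ arises from $\Phi(M)$ by row and column operations. So $(a)$ is preserved.

For $(b)$, substitute maps $(\F^d)^\nu\to(\F^d)^{\nu+1}$ as follows: $w_1$ appends a zero, $w_2$ prepends a zero, and $w_3$ is $(Y_1\ \cdots\ Y_\nu)$ padded with zero rows. A vector $(\xi_1,\dots,\xi_\nu)$ is killed by the lower block rows exactly if there is a $v$ such that each $\xi_i$ has $v$ in position $i$ and zeros elsewhere. The top block row then gives $M(Y)v$. So the kernel is isomorphic to that of $M(Y)$. As $M$ and $M'$ have the same size, $(b)$ is preserved.
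\end{proof}

\subsection{A Catalysis Problem}\label{sec:cat}

Let $M$ be a $p\times q$ pencil in $m\geq3$ variables. We build a pencil $\wh M$ from two diagonal blocks, a core and a tag.

The {\em tag} depends only on $m$. Let $s=\binom m2$, and give the pairs $\{i,k\}$ distinct numbers $s_{ik}\in\{1,\dots,s\}$. For each pair, the tag has one $1\times1$ block $(x_i+x_k)$, then $s_{ik}$ copies of the $1\times2$ block $(x_i\ x_k)$, and $s-s_{ik}$ copies of its transpose. Each slice of the tag has rank $r_1=(m-1)(s+1)$.

For the {\em core}, let $V$ be a space of dimension $d=p+q+w$, where $w>p+q+r_1$. Factor $M_i=\pi_i\kappa_i$ with $\kappa_i:\F^q\to V$ injective and $\pi_i:V\to\F^p$ surjective. The $i$-th slice of the core is the map
\begin{equation}\label{eq:core}
\Bigl\{\xi\in V^m:\sum_j\pi_j\xi_j=0\Bigr\}\longrightarrow V^m\big/\{(\kappa_1v,\dots,\kappa_mv):v\in\F^q\}
\end{equation}
that keeps $\xi_i$ and replaces the other coordinates by $0$.

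Up to row and column operations, the core does not depend on the factorization. Indeed, suppose that $\pi\kappa=\pi'\kappa'$. The map $\kappa v\mapsto\kappa'v$ takes $\operatorname{im}\kappa\cap\ker\pi$ onto $\operatorname{im}\kappa'\cap\ker\pi'$. Extend it so that it takes $\ker\pi$ onto $\ker\pi'$, and then match lifts of a basis of a complement of $\operatorname{im}\pi\kappa$. This gives an automorphism $G$ of $V$ with $G\kappa=\kappa'$ and $\pi'G=\pi$. Apply one such $G$ in each coordinate of $V^m$.

For definiteness, take $V=\F^q\oplus\F^p\oplus\F^w$, let $\kappa_iv=(v,M_iv,0)$, and let $\pi_i$ be the second projection. Represent each class on the right of~\eqref{eq:core} by the element whose first coordinate has $\F^q$-component zero. Then the entries of $\wh M$ are integer affine functions of those of $M$.

\begin{observation}\label{obs:hat}
Let $X=\wh M$ and $r=d+r_1$.
\begin{enumerate}
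\item Each $X_i$ has rank $r$, and $x_iI_w$ is a diagonal block of $X$.
\item For matrices $c_1,\dots,c_m$ of equal size and any $j$,
\[ \rk\sum_iX_i\otimes c_i\geq r\rk c_j+\sum_{i\neq j}\rk c_i. \]
\item $K(X)=K_0\oplus\bigoplus_{i<k}K_{ik}$ and $J(X)=J_0\oplus\bigoplus_{i<k}J_{ik}$, where $\dim K_{ik}=1+s_{ik}$ and $\dim J_{ik}=1+s-s_{ik}$.
\item $X^\vee$ is block diagonal with respect to these sums. On $J_0\times K_0$ it is $M$. On $J_{ik}\times K_{ik}$ it has a single nonzero entry, $x_i+x_k$.
\end{enumerate}
\end{observation}

To see this, note that $m\geq3$. So the left side of~\eqref{eq:core} projects onto any two coordinates, and any two coordinates inject into the right side. Thus the slices of the core have rank $d$, and the core contributes nothing to $K_{ik}$ or $J_{ik}$. The summands $\F^w$ give the blocks $x_iI_w$. What remains of $X_i$ has rank $r-w<w$, so the rank in part 2 is at least
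\[ w\sum_i\rk c_i+(r-w)\Bigl(\rk c_j-\sum_{i\neq j}\rk c_i\Bigr). \]
The spaces $K_0$ and $J_0$ of the core are given by the tuples $(\kappa_iv)_i$ and $(\lambda\pi_i)_i$, on which the $i$-th form takes the value $\lambda M_iv$. The remaining claims can be read off from the blocks of the tag.

Given two pencils $M,M'$ in the same variables, we build $\wh M$ and $\wh{M'}$ with the same $d$, and pad them with zeros to the same format. In the next two lemmas, $S$ and $T$ are these two tensors, in either order. The {\em minimum rank} of a tensor $C\neq0$ is the least rank of a nonzero matrix in the span of its slices over $\Fb$.

\begin{lemma}\label{lem:mixed}
Let $\F$ be algebraically closed, and let $C$ have minimum rank $\rho$. If $S\kr C\dg T\kr C$, then there are indices $j_1,\dots,j_m$, not all equal, matrices $c_1,\dots,c_m$ of rank $\rho$, and $t_i,g,h$ over $\F((\eps))$ such that
\begin{equation}\label{eq:mixed}
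t_i\,g(S_i\otimes I_\rho)h=T_{j_i}\otimes c_i+O(\eps)\qquad(1\leq i\leq m).
\end{equation}
If $S\kr C\geq T\kr C$, then $t_i,g,h$ can be chosen constant.
\end{lemma}
\begin{proof}
We may assume that the slices of $C$ form a basis of their span $L$. Let $\mathcal M$ be the space of matrices of the size of the slices of $S\kr C$. View $S\kr C$ as the linear map $\lambda_S:\F^m\otimes L\to\mathcal M$ with $\lambda_S(\mathbf e_j\otimes c)=S_j\otimes c$, where $\mathbf e_j$ is a unit vector. Define $\lambda_T$ similarly. By Observation~\ref{obs:hat} (part 2), both maps are injective. Moreover, for both maps the nonzero vectors whose image has rank at most $r\rho$ are exactly the $\mathbf e_j\otimes c$ with $\rk c=\rho$.

Let $\mathcal O\subseteq\mathbb P(\mathcal M)^m$ consist of all tuples $(g(S_i\otimes I_\rho)h)_i$ with nonzero members, where $g,h$ are constant. Let $Z_S,Z_T\subseteq\mathbb P(\F^m\otimes L)^m$ be the preimages of $\mathcal O$ under $\lambda_S,\lambda_T$. Every point of these constructible sets has the form $(\mathbf e_{j_i}\otimes c_i)_i$ with $\rk c_i=\rho$. Call the point {\em pure} if all $j_i$ are equal. We have to find a point of $Z_T$ that is not pure.

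The set $Z_S$ has such a point, namely $(\mathbf e_i\otimes c)_i$ for any $c\in L$ of rank $\rho$. Also, each pure point of $Z_T$ belongs to $Z_S$, because $S_j$ and $T_j$ have the same size and rank. So if all points of $Z_T$ are pure, then $Z_T\subsetneq Z_S$.

Suppose that $S\kr C\geq T\kr C$. Then $\lambda_T(v)=g\lambda_S(\phi v)h$ for some $g,h$ and a linear map $\phi$, which is invertible because $\lambda_T$ is injective. The automorphism $\phi^{-1}$ maps $Z_S$ into $Z_T$. But an automorphism cannot map a constructible set $Z$ onto a proper subset of $Z$. (This is a case of the Ax--Grothendieck theorem. By Noetherianity the automorphism maps $\overline Z$ onto itself. Its inverse then maps $\overline Z\setminus Z$ into itself, and we use induction on the dimension.) This settles the case of restrictions.

For degenerations, replace $\mathcal O$ by its closure, and let $Z_S,Z_T$ be the scheme-theoretic preimages. Their closed points still have the form above, and a point of $Z_T$ that is not pure gives~\eqref{eq:mixed}. Suppose that all closed points of $Z_T$ are pure. We claim that $Z_T\subseteq Z_S$ as schemes.

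Let $R$ be the local ring of $Z_T$ at a closed point with common index $j$, and let $(v_i)_i$ represent the corresponding $R$-valued point. Write $v_i=\sum_k\mathbf e_k\otimes c_{ik}$. The matrix $\lambda_T(v_i)$ has an invertible minor of order $r\rho$, and all its larger minors vanish. So its cokernel is free. By Observation~\ref{obs:hat} (part 1), $c_{ik}$ is a diagonal block of this matrix. Hence the cokernel of $c_{ik}$ is projective, and thus free. For $k\neq j$ the entries of $c_{ik}$ lie in the maximal ideal, so the rank of this cokernel is the number of rows, which forces $c_{ik}=0$. Therefore $v_i=\mathbf e_j\otimes c_{ij}$. The tuples $(\lambda_S(v_i))_i$ and $(\lambda_T(v_i))_i$ now differ by constant invertible row and column operations, which preserve $\overline{\mathcal O}$. This proves the claim.

For a linear map $\lambda:\F^m\otimes L\to\mathcal M$, pull back the forms of multidegree $(n,\dots,n)$ that vanish on $\mathcal O$. Let $H_\lambda(n)$ be the codimension of the resulting space among all forms of that multidegree. For large $n$, the numbers $H_{\lambda_S}(n)$ and $H_{\lambda_T}(n)$ are the values of the Hilbert polynomials of $Z_S$ and $Z_T$. Since $Z_T$ is a proper closed subscheme of $Z_S$, we have $H_{\lambda_T}(n)<H_{\lambda_S}(n)$ for large $n$. On the other hand, $H_\lambda(n)$ is the corank of a matrix that depends polynomially on $\lambda$, and it is invariant under invertible $g,h,\phi$. It cannot decrease under degeneration, a contradiction.
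\end{proof}

\begin{lemma}\label{lem:identity}
Let $\F$ be algebraically closed, and let $C$ have minimum rank $\rho$. If $S\kr C\dg T\kr C$, then $S^{(\rho)}\dg_sT^{(\rho)}$. If $S\kr C\geq T\kr C$, then $S^{(\rho)}\geq_sT^{(\rho)}$.
\end{lemma}
\begin{proof}
Start from~\eqref{eq:mixed}. The slices $S_i\otimes I_\rho$ and $T_{j_i}\otimes c_i$ all have rank $r\rho$, so Lemma~\ref{lem:dual} applies. Suppose that $j_i\neq j_k$. Let $\rho',\rho''\leq\rho$ be the dimensions of the intersections of the column spaces, and of the row spaces, of $c_i$ and $c_k$. Comparing the spaces $K_{ik}$ and $J_{ik}$ gives
\[ (1+s_{ik})\rho\leq(1+s_{j_ij_k})\rho',\qquad(1+s-s_{ik})\rho\leq(1+s-s_{j_ij_k})\rho''. \]
Hence $s_{j_ij_k}=s_{ik}$, that is, $\{j_i,j_k\}=\{i,k\}$, and $\rho'=\rho''=\rho$.

There is at least one pair with $j_i\neq j_k$. For any third index $l$, the value $j_l$ differs from one of these two, say from $j_i$. Then $j_i\in\{i,k\}\cap\{i,l\}$, so $j_i=i$, $j_k=k$ and $j_l=l$. Thus $j_i=i$ for all $i$, and all $c_i$ have the same column space and the same row space. After multiplying~\eqref{eq:mixed} by constant matrices, we may assume that the $c_i$ are invertible $\rho\times\rho$ matrices.

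The dual of $(T_i\otimes c_i)_i$ is $(T_i^\vee\otimes c_i^{-1})_i$. For $i\neq1$, apply Lemma~\ref{lem:dual} to the spaces $K_{1i}$ and $J_{1i}$ of $S^{(\rho)}$. By dimension, their limits are the corresponding spaces of $(T_i\otimes c_i)_i$. For $S^{(\rho)}$, the first and the $i$-th form agree on $J_{1i}\times K_{1i}$. So there is a matrix $\Omega$ over $\F((\eps))$ with
\[ t_1^{-1}\Omega\to E\otimes c_1^{-1},\qquad t_i^{-1}\Omega\to E\otimes c_i^{-1}, \]
where $E$ has a single nonzero entry. Both limits are nonzero. It follows that $t_i/t_1$ tends to a nonzero constant $\alpha_i$, and that $c_i=\alpha_ic_1$. Therefore $t_1g(S_i\otimes I_\rho)h=T_i\otimes c_1+O(\eps)$ for all $i$. Replacing $g$ by $t_1(I\otimes c_1^{-1})g$ completes the proof. If $t_i,g,h$ were constant, the new matrices are constant too.
\end{proof}

We can now relate catalysis to the original pencils.

\begin{lemma}\label{lem:trans}
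Let $M,M'$ be pencils over $\F$ in $m\geq3$ variables, and let $C$ have minimum rank $\rho$.
\begin{enumerate}
\item[$(a)$] If $gM^{(N)}h=M'^{(N)}$ with $g$ surjective and $h$ injective, then $\wh{M'}^{(N)}\geq_s\wh M^{(N)}$.
\item[$(b)$] If $\wh{M'}\kr C\geq\wh M\kr C$, then $M^{(\rho)}\geq_sM'^{(\rho)}$ over $\Fb$.
\end{enumerate}
If $M$ and $M'$ have the same size, then in addition:
\begin{enumerate}
\item[$(c)$] If $M^{(N)}\dg_sM'^{(N)}$, then $\wh M^{(N)}\dg_s\wh{M'}^{(N)}$.
\item[$(d)$] If $\wh M\kr C\dg\wh{M'}\kr C$, then $\rk M(Y)\geq\rk M'(Y)$ for all $Y$.
\end{enumerate}
\end{lemma}

Note that the direction is reversed in $(a)$ and $(b)$.

\begin{proof}
The tags agree, so in $(a)$ and $(c)$ only the cores matter. The $N$-fold multiple of the core of $M$ is the core of $M^{(N)}$, built on $V^N$.

$(a)$ If $\pi_i\kappa_i$ is a factorization for $M^{(N)}$, then $(g\pi_i)(\kappa_ih)$ is one for $M'^{(N)}$. With the latter, the domain in~\eqref{eq:core} is larger, and the subspace that we divide by is smaller. So the core of $M^{(N)}$ is a slicewise restriction of the core of $M'^{(N)}$.

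$(b)$ Let $S=\wh{M'}$ and $T=\wh M$. Lemma~\ref{lem:identity} gives $g,h$ over $\Fb$ with $gS^{(\rho)}h=T^{(\rho)}$. By Lemma~\ref{lem:dual}, these preserve the forms, and $h$ maps each $J_{ik}(S^{(\rho)})$ onto $J_{ik}(T^{(\rho)})$. Let $a\in K_0(S^{(\rho)})$ and $\beta\in J_0(S^{(\rho)})$. Then $ga$ is orthogonal to every $J_{ik}(T^{(\rho)})$ under every form. Marking the components in $J_0$ and $K_0$ by a superscript $0$, we obtain
\[ \langle\beta,a\rangle_i=\langle\beta h,ga\rangle_i=\langle(\beta h)^0,ga\rangle_i=\langle(\beta h)^0,(ga)^0\rangle_i. \]
By Observation~\ref{obs:hat} (part 4), this says that $M^{(\rho)}\geq_sM'^{(\rho)}$.

$(c)$ Let $gM^{(N)}h=M'^{(N)}+O(\eps)$ with $g,h$ invertible. As in $(a)$, the core of $gM^{(N)}h$ arises from that of $M^{(N)}$ by row and column operations over $\F((\eps))$. The explicit core depends affinely on the pencil, so it tends to the core of $M'^{(N)}$.

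$(d)$ Let $S=\wh M$ and $T=\wh{M'}$. By Lemma~\ref{lem:identity}, $S^{(\rho)}\dg_sT^{(\rho)}$ over $\Fb$. Since $M$ and $M'$ have the same size, $\dim K(S)=\dim K(T)$ and $\dim J(S)=\dim J(T)$. Lemma~\ref{lem:dual} therefore gives $(S^\vee)^{(\rho)}\dg_s(T^\vee)^{(\rho)}$. We have $S^\vee=\diag(M,B)$ and $T^\vee=\diag(M',B)$, where $B$ is the dual of the tag. Now compare ranks at $Y$.
\end{proof}

As a first application, the converse of Lemma~\ref{lem:copies}$(a)$ fails.

\begin{corollary}
Over every field there are tensors with $S\kr E_2\geq T\kr E_2$, but $S^n\not\geq T^n$ for all $n\geq1$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:eq} to Example~\ref{ex:even}, and let $S=\wh{M'}$ and $T=\wh M$, with $d$ chosen so that $r$ is odd. The first claim is Lemma~\ref{lem:trans}$(a)$. If $S^n\geq T^n$, then the catalyst of Lemma~\ref{lem:copies}$(a)$ has minimum rank $r^{n-1}$, by Observation~\ref{obs:hat} (part 2). Lemma~\ref{lem:trans}$(b)$ would give a solution of odd size.
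\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $(i)$ and $(ii)$, start with an instance of Lemma~\ref{lem:slob}. Lemmas~\ref{lem:group} and~\ref{lem:eq} turn it into pencils $M,M'$. Let $S=\wh{M'}\kr E_2$ and $T=\wh M\kr E_2$. If $w$ is nontrivial in a finite quotient, the system has a solution of size $2^n$ for some $n\geq1$. Then $S^n\geq T^n$ by Lemmas~\ref{lem:trans}$(a)$ and~\ref{lem:copies}$(b)$. This implies that there is a catalyst, by Lemma~\ref{lem:copies}$(a)$. If there is a catalyst $C$, then Lemma~\ref{lem:trans}$(b)$, applied to $E_2\kr C$, gives a solution over $\Fb$, so $w$ is nontrivial in a finite quotient. The three conditions are therefore equivalent.

For $(iii)$ and $(iv)$, start with an instance of Lemma~\ref{lem:collatz}, and take $M,M'$ from Lemma~\ref{lem:rank}. The tensors $S=\wh M\kr E_2$ and $T=\wh{M'}\kr E_2$ have three slices. If the orbit contains $t_+$, both answers are positive by Lemmas~\ref{lem:trans}$(c)$ and~\ref{lem:copies}. If it contains $t_-$, both answers are negative by Lemmas~\ref{lem:trans}$(d)$ and~\ref{lem:copies}$(a)$.
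\end{proof}

\subsection{Universality}

Our tensors depend affinely on the coefficients of the system. A single system with one parameter is therefore enough to fix their format.

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
By Matiyasevich's theorem~\cite{M70}, there is an integer polynomial $P$ such that $W$ is the set of first coordinates of the zeros of $P$ in $\mathbb{Z}^{k+1}$. Write $[A,B]=AB-BA$, and consider the system
\begin{gather*}
[H_j,X_j]=2X_j,\quad[H_j,Y_j]=-2Y_j,\quad[X_j,Y_j]=H_j,\quad[H_i,H_j]=0\qquad(0\leq i,j\leq k),\\
(H_0-\theta)Z=0,\qquad P(H_0,\dots,H_k)Z=0,\qquad1-Z=[A,B].
\end{gather*}

Take a solution of size $N$ over $\Fb$. The trace of $Z$ is $N$, so $Z\neq0$. Hence $\ker(H_0-\theta)\cap\ker P(H_0,\dots,H_k)$ is nonzero. It is invariant under the commuting matrices $H_j$, and so contains a common eigenvector. Each $H_j$ is part of a representation of $\mathfrak{sl}_2$, and so has integer eigenvalues. Thus $\theta\in W$.

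Conversely, let $P(y_0,\dots,y_k)=0$ with integers $y_j$ and $y_0=\theta$. Take the tensor product of the irreducible representations of highest weights $|y_j|$, with the $j$-th triple acting on the $j$-th factor. It has a basis vector of weight $(y_0,\dots,y_k)$. Add trivial representations to reach any large size $N$, and let $Z$ be $N$ times the coordinate projection onto that vector. Then $1-Z$ is diagonal with trace $0$, so it is the commutator of a shift and a weighted opposite shift. We obtain rational solutions of all large sizes.

Apply Lemma~\ref{lem:eq}, and let $S=\wh{M'}\kr E_2$ and $T=\wh M\kr E_2$. Then $S$ does not depend on $\theta$, and $T=T'+\theta T''$ for integer tensors $T',T''$. As in the proof of Theorem~\ref{thm:main}, each of $(i)$ and $(ii)$ is equivalent to $\theta\in W$.
\end{proof}

\section{Open Questions}

We do not know whether degeneration is undecidable in a fixed format, or restriction for three slices. What happens for two slices, where the Kronecker normal form classifies $S$ and $T$, but not the catalyst? Is it decidable whether a direct sum of copies of $S$ restricts to a direct sum of as many copies of $T$? Finally, Strassen's asymptotic restriction allows $2^{o(n)}$ direct summands $S^n$ to be used for one $T^n$. Our proof needs both sides to have equally many independent slices, and so says nothing about that relation. Is it decidable?

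\end{document}
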